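\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\RF}{\mathrm{RF}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
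\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Thresholds for $L^p$-approximation of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $1\le p\le\infty$ there are groups that cannot be approximated by
unitary matrices in the Schatten $p$-norm. We show that these approximation
properties are pairwise distinct: for every rational $r\ge1$ we give a finitely
presented group that is approximated exactly when $p>r$. We also construct a
finitely presented solvable group that is approximated only for $p=\infty$, and
we show that Abels' non-residually finite group is approximated exactly when
$p>2$. This answers two questions from Thom's ICM address of 2018.
\end{abstract}

\maketitle

\section{Introduction}

All abstract groups in this paper are countable. For $A\in\M_d(\C)$ and
$1\le p<\infty$, let $\|A\|_p=\Tr(|A|^p)^{1/p}$ be the unnormalized
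\emph{Schatten $p$-norm}, and let $\|A\|_\infty=\|A\|_{\op}$ be the operator
norm. A sequence of maps $\varphi_n:\Gamma\to\U(d_n)$, with $d_n\ge1$, is called
\begin{enumerate}
\item a \emph{$p$-asymptotic homomorphism} if
$\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|_p\to0$ for all $g,h\in\Gamma$;
\item \emph{separating} if $\liminf_n\|\varphi_n(g)-1\|_p>0$ for all $g\ne1$.
\end{enumerate}
The group $\Gamma$ is \emph{$\scG_p$-approximated} if it has a separating
$p$-asymptotic homomorphism. It is \emph{$\scG_p$-stable} if every
$p$-asymptotic homomorphism $\varphi_n$ admits homomorphisms
$\rho_n:\Gamma\to\U(d_n)$ with $\|\varphi_n(g)-\rho_n(g)\|_p\to0$ for all $g$.
For $p=2$ one speaks of \emph{Frobenius approximated} groups, and for $p=\infty$
of \emph{MF} groups.

Groups that are not $\scG_p$-approximated were found by De Chiffre, Glebsky,
Lubotzky and Thom \cite{DGLT} for $p=2$, by Lubotzky and Oppenheim \cite{LO} for
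$1<p<\infty$, and by Bachner, Dogon and Lubotzky \cite{BDL} for $p=1$. To recall
the last result, write $\ker_{\RF}(\Gamma)$ for the intersection of the finite
index subgroups of $\Gamma$. A finitely generated group is \emph{of
Deligne-type} if this subgroup contains a central element of order $2$. By
\cite[Theorem 1.3]{BDL}, a $\scG_q$-stable group of Deligne-type is not
$\scG_p$-approximated for any $p\le q$. In 2026 non-MF groups were constructed
as well. In particular, Fournier-Facio, Sauer and Schesler show that for large
$n$ the Brin--Thompson group $nV$ is not $\scG_p$-approximated for any
$1\le p\le\infty$; see the appendix of \cite{FFSS} and the references there.

These results leave two matters open. First, none of them exhibits a group that
is approximated for one exponent and not for another. Second, all the examples
are non-amenable. Amenable groups are MF by \cite{TWW}, and Thom asked whether
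all amenable, or even all solvable or nilpotent, groups are Frobenius
approximated. He also asked whether Frobenius approximation passes to central
quotients and to crossed products by $\Z$ \cite[Questions 3.4 and 3.5]{Thom}. We
settle both matters, by a method that uses neither stability nor property (T).
Our convention for commutators is $[x,y]=xyx^{-1}y^{-1}$.

\begin{definition}\label{def:group}
For an integer $k\ge1$ and an even integer $m\ge2$, let $\Gamma_{k,m}$ be the
group with generators $t,a_1,\dots,a_k,x_1,\dots,x_k,J$, where $J$ is central,
and relations
\[
J^2=1,\qquad [a_i,a_j]=1,\qquad ta_it^{-1}=a_i^m,\qquad
[x_i,a_j]=J^{\delta_{ij}}\qquad(1\le i,j\le k).
\]
Put $r(k,m)=k/\log_2m$.
\end{definition}

\begin{theorem}\label{thm:main}
The finitely presented group $\Gamma_{k,m}$ is of Deligne-type, and for
$1\le p\le\infty$,
\[
\Gamma_{k,m}\text{ is $\scG_p$-approximated}\quad\Longleftrightarrow\quad
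p>r(k,m).
\]
It has a solvable quotient $\Sigma_{k,m}$ of Deligne-type for which the same
equivalence holds. Moreover, if $p\le r(k,m)$, then every homomorphism from
$\Gamma_{k,m}$ to a $\scG_p$-approximated group kills $J$.
\end{theorem}

For example, the group
\[
\Gamma_{1,2}=\langle t,a,x,J\mid J\text{ central},\ J^2=1,\ tat^{-1}=a^2,\
xax^{-1}=Ja\rangle
\]
is not $\scG_1$-approximated, although it is $\scG_p$-approximated for every
$p>1$. Replacing $a^2$ by $a^4$ gives a finitely presented group of Deligne-type
that is approximated for all $p\ge1$. Thus the stability hypothesis in
\cite[Theorem 1.3]{BDL} cannot simply be deleted.

\begin{corollary}\label{cor:distinct}
For every rational $r\ge1$ there is a finitely presented group that is
$\scG_p$-approximated exactly when $p>r$. For every real $r>1$ there is a
solvable group that is $\scG_p$-approximated exactly when $p\ge r$. The classes
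of $\scG_p$-approximated groups, $1\le p\le\infty$, are pairwise distinct, even
among finitely presented groups and among finitely generated solvable groups.
\end{corollary}

The relations of Definition \ref{def:group} also occur in classical examples.
For a commutative ring $R$, let $\Ab_n(R)$ be the group of invertible upper
triangular $n\times n$ matrices over $R$ whose first and last diagonal entries
are $1$. The elementary matrices $e_{1n}(y)$, $y\in R$, are central in it. Put
\[
\Delta_n=\Ab_n(\Z[\tfrac12])/e_{1n}(\Z).
\]
Up to finite index, $\Delta_4$ is Abels' finitely presented solvable group that
is not residually finite \cite{Abels}.

\begin{theorem}\label{thm:solvable}
\leavevmode
\begin{enumerate}
\item For $n\ge4$, the finitely presented solvable group $\Delta_n$ is
$\scG_p$-approximated if and only if $p>n-2$.
\item There is a finitely presented solvable group of derived length $3$ that is
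$\scG_p$-approximated if and only if $p=\infty$.
\end{enumerate}
\end{theorem}

Part (2) is optimal in two respects: solvable groups are MF, and finitely
generated metabelian groups are residually finite \cite{Hall}. The case $p=2$ of
the next corollary answers Thom's two questions.

\begin{corollary}\label{cor:thom}
Let $1\le p<\infty$. The class of $\scG_p$-approximated groups contains all
nilpotent groups, but not all finitely presented solvable groups. It is closed
neither under central quotients nor under semidirect products with $\Z$.
\end{corollary}

All the non-approximation statements above come from one inequality for
matrices. Let $\tau=\frac1d\Tr$ and $\|A\|_{\tr}=\tau(|A|)$ on $\M_d(\C)$.

\begin{theorem}\label{thm:ineq}
Let $k,m$ be as in Definition \ref{def:group} and let $r=r(k,m)$. There is
$c=c(k,m)>0$ with the following property. If
$T,A_1,\dots,A_k,X_1,\dots,X_k\in\U(d)$ and all the numbers
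\[
\|A_iA_j-A_jA_i\|_{\tr},\qquad \|TA_iT^*-A_i^m\|_{\tr},\qquad
\|X_iA_j-(-1)^{\delta_{ij}}A_jX_i\|_{\tr}
\]
are at most $\eps$, then $\eps\ge c\,d^{-1/r}$.
\end{theorem}

The exponent is sharp, even if the errors are measured in the operator norm. The
closest earlier work is that of Slofstra and Vidick \cite[Section 3]{SV}, from
which we take the idea of playing a Baumslag--Solitar relation against a central
involution. For a quotient of $\Gamma_{1,2}$ and errors $\eps$ in the normalized
Hilbert--Schmidt norm, they place the least possible dimension between
$\eps^{-2/3}$ and $\eps^{-1}$, up to constants. Theorem \ref{thm:ineq} closes
this gap (Remark \ref{rem:SV}). Slofstra \cite{Slo} obtained a superpolynomial
lower bound for another finitely presented group. Together with Lemma
\ref{lem:character} below, his bound also yields a group that fails
$\scG_p$-approximation for all finite $p$. That group is not amenable, and no
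approximations of it are given there.

Finally, we record that the criterion of \cite{BDL} extends beyond groups of
Deligne-type. Part (1) below contains \cite[Theorem 1.3]{BDL}.

\begin{proposition}\label{prop:stable}
Let $1\le p\le q\le\infty$, and let $\Gamma$ be finitely generated,
$\scG_q$-stable and $\scG_p$-approximated. Then:
\begin{enumerate}
\item $\ker_{\RF}(\Gamma)$ is torsion-free;
\item if $q<\infty$, then $\ker_{\RF}(\Gamma)$ is nilpotent of class less than
$q/p$;
\item if $p=1$ and $q=\infty$, then $\Gamma$ is residually finite.
\end{enumerate}
\end{proposition}

For (3) we show that every $\scG_1$-approximated group is MF. This, and the
shape of our examples, suggests a question.

\begin{question}
For $1\le p<q\le\infty$, is every $\scG_p$-approximated group
$\scG_q$-approximated?
\end{question}

\section{Preliminaries}

\subsection{Matrix norms and asymptotic homomorphisms}

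Let $\|A\|_{\HS}=\tau(A^*A)^{1/2}$. For $A\in\M_d(\C)$ and
$1\le p\le q\le\infty$, comparison of singular values gives
\begin{equation}\label{eq:norms}
\begin{gathered}
\|A\|_q\le\|A\|_p\le d^{1/p}\|A\|_{\op},\qquad
\|A\|_{\tr}\le d^{-1/p}\|A\|_p,\\
\|A\|_{\HS}^2\le\|A\|_{\op}\|A\|_{\tr}.
\end{gathered}
\end{equation}
All these norms are unitarily invariant. Hence replacing one factor in a product
of unitaries changes the product by the distance between the old and the new
factor.

In particular, suppose that $\Gamma=G/N$ and that $\Phi_n:G\to\U(d_n)$ are
homomorphisms with $\|\Phi_n(w)-1\|_p\to0$ for all $w$ in a set that normally
generates $N$. Then the same holds for all $w\in N$. Composing $\Phi_n$ with a
set-theoretic section $\Gamma\to G$ therefore gives a $p$-asymptotic
homomorphism of $\Gamma$. Changing the section changes its value at each element
by $o(1)$.

Call $g\in\Gamma$ \emph{$p$-visible} if $\liminf_n\|\varphi_n(g)-1\|_p>0$ for
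some $p$-asymptotic homomorphism $\varphi_n$ of $\Gamma$. If a homomorphic image
of $g$ is $p$-visible, then so is $g$. A nontrivial permutation matrix is at
distance at least $\sqrt2$ from $1$ in every Schatten norm, so an element that
survives in a finite quotient is $p$-visible for all $p$.

\begin{lemma}\label{lem:visible}
A group is $\scG_p$-approximated if and only if all its nontrivial elements are
$p$-visible.
\end{lemma}

\begin{proof}
One direction is clear. For the other, list the nontrivial elements as
$g_1,g_2,\dots$. Choose $p$-asymptotic homomorphisms $\varphi^{(j)}$ and numbers
$\delta_j>0$ with $\|\varphi^{(j)}_\nu(g_j)-1\|_p\ge\delta_j$ for all $\nu$.
Given $n$, take $\nu$ so large that
$\varphi^{(1)}_\nu,\dots,\varphi^{(n)}_\nu$ are multiplicative up to $n^{-2}$ on
pairs from $\{1,g_1,\dots,g_n\}$, and let $\varphi_n$ be their direct sum.
\end{proof}

The next lemma iterates the passage to an eigenspace used in
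\cite[Section 2]{SV} and in the proof of \cite[Proposition 1.5]{BDL}.

\begin{lemma}\label{lem:character}
Let $Z\le\Gamma$ be a finite central subgroup of exponent $2$, and let $z\in Z$
be $p$-visible in $\Gamma$. There are a character $\chi:Z\to\{\pm1\}$ with
$\chi(z)=-1$ and a $p$-asymptotic homomorphism $\psi_n$ of $\Gamma$ such that
$\|\psi_n(y)-\chi(y)1\|_p\to0$ for all $y\in Z$.
\end{lemma}

\begin{proof}
Let $\varphi_n$ be a $p$-asymptotic homomorphism and let $y\in Z$. Moving each
eigenvalue of $\varphi_n(y)$ to a nearest point of $\{\pm1\}$ gives a
self-adjoint unitary $U_n$ with
$\|U_n-\varphi_n(y)\|_p\le\|\varphi_n(y)^2-1\|_p\to0$. After passing to a
subsequence, there is a sign $\epsilon$ such that $P_n=(1+\epsilon U_n)/2$ is
nonzero for all $n$. As $y$ is central,
$\|P_n\varphi_n(g)-\varphi_n(g)P_n\|_p\to0$ for every $g$.

The operators $M_n(g)=P_n\varphi_n(g)P_n$ on the range of $P_n$ are therefore
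asymptotically multiplicative, and $\|M_n(g)^*M_n(g)-P_n\|_p\to0$. A unitary
factor in the polar decomposition of $M_n(g)$ lies within
$\|M_n(g)^*M_n(g)-P_n\|_p$ of $M_n(g)$. These unitaries form a $p$-asymptotic
homomorphism that sends $y$ asymptotically to the scalar $\epsilon$. Every
element that $\varphi_n$ sent asymptotically to a scalar is still sent
asymptotically to that scalar.

Start with a $\varphi_n$ witnessing the visibility of $z$, and with $y=z$. Then
$U_n\ne1$ for large $n$, so we may take $\epsilon=-1$. Now repeat the
construction for the other members of an $\F_2$-basis of $Z$ containing $z$.
\end{proof}

\subsection{Almost commuting involutions}

Define $\sgn$ on the unit circle by $\sgn(e^{i\theta})=1$ for $0\le\theta<\pi$
and $\sgn(e^{i\theta})=-1$ otherwise. This function is odd. The following lemma
is a form of Connes' trick of averaging over spectral cuts \cite{Connes}.

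\begin{lemma}\label{lem:round}
Let $U,W\in\U(d)$ and $\epsilon\in\{\pm1\}$. Let $S=\sgn(\zeta U)$, where
$\zeta$ is uniformly distributed on the unit circle. Then
\[
\E\,\|WS-\epsilon SW\|_{\HS}\le\big(2\|WU-\epsilon UW\|_{\HS}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $P_\lambda$ and $Q_\mu$ be the spectral projections of $U'=WUW^*$ and
$U''=\epsilon U$. The numbers $w_{\lambda\mu}=\tau(P_\lambda Q_\mu)$ are
nonnegative and sum to $1$. For every function $f$,
\[
\|f(U')-f(U'')\|_{\HS}^2=\sum_{\lambda,\mu}w_{\lambda\mu}|f(\lambda)-f(\mu)|^2.
\]
The probability that $\sgn(\zeta\lambda)\ne\sgn(\zeta\mu)$ is the arc distance
from $\lambda$ to $\mu$ divided by $\pi$, which is at most $|\lambda-\mu|/2$.
Hence
\[
\E\,\|WSW^*-\epsilon S\|_{\HS}^2\le2\sum_{\lambda,\mu}w_{\lambda\mu}|\lambda-\mu|
\le2\|U'-U''\|_{\HS}.
\]
The claim follows by Jensen's inequality.
\end{proof}

The next lemma bounds the dimension from below. Slofstra \cite{Slo} obtains a
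bound of this kind for Clifford relations from the Gowers--Hatami theorem. Here
only a triangular system of relations is available, and we argue directly. The
first step is modelled on the Fourier analysis of the linearity test
\cite{BCHKS}.

\begin{lemma}\label{lem:count}
Let $S_1,\dots,S_N,V_1,\dots,V_N\in\U(d)$, with every $S_a$ self-adjoint. If
\[
\eta:=\sum_{a<b}\|S_aS_b-S_bS_a\|_{\HS}
+\sum_{a\le b}\|V_aS_b-(-1)^{\delta_{ab}}S_bV_a\|_{\HS}\le\frac14,
\]
then $d\ge2^{N-2}$.
\end{lemma}

\begin{proof}
Put $P_a^0=(1+S_a)/2$ and $P_a^1=(1-S_a)/2$. For $\alpha,\beta\in\F_2^N$ let
\[
K_\alpha=P_1^{\alpha_1}\cdots P_N^{\alpha_N},\qquad
W_\beta=S_1^{\beta_1}\cdots S_N^{\beta_N}
=\sum_\alpha(-1)^{\alpha\cdot\beta}K_\alpha .
\]
Since $\sum_\alpha K_\alpha K_\alpha^*=1$, the formula
$\mu(\alpha)=\|K_\alpha\|_{\HS}^2$ defines a probability measure on $\F_2^N$.

\emph{Step 1: the atoms of $\mu$ cannot be much smaller than $1/d$.}
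One passes from $W_\beta W_\gamma$ to $W_{\beta+\gamma}$ by interchanging each
pair $S_a,S_b$ at most once. So $\|W_\beta W_\gamma-W_{\beta+\gamma}\|_{\HS}\le\eta$,
and
\[
\operatorname{Re}\tau(W_\beta W_\gamma W_{\beta+\gamma}^*)\ge1-\eta^2/2\ge31/32.
\]
The average of $W_\beta W_\gamma W_{\beta+\gamma}^*$ over $\beta,\gamma$ is
$\sum_\alpha K_\alpha K_\alpha K_\alpha^*$. Also
$|\tau(K_\alpha K_\alpha K_\alpha^*)|\le\|K_\alpha\|_{\op}\,\mu(\alpha)$, and
$\|K_\alpha\|_{\op}$ is at most both $1$ and $\sqrt{d\mu(\alpha)}$. Therefore
\begin{equation}\label{eq:atoms}
\sum_\alpha\mu(\alpha)\min\big\{1,\sqrt{d\mu(\alpha)}\big\}\ge\frac{31}{32}.
\end{equation}

\emph{Step 2: $\mu$ is close to uniform.} For $1\le a\le N+1$ define a
probability measure by
\[
\nu_a(\alpha)=2^{-(a-1)}\|P_a^{\alpha_a}\cdots P_N^{\alpha_N}\|_{\HS}^2 .
\]
Then $\nu_1=\mu$, and $\nu_{N+1}$ is uniform. Fix $a\le N$ and write $S=S_a$.
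For $\theta=(\alpha_{a+1},\dots,\alpha_N)$ put
$L_\theta=P_{a+1}^{\alpha_{a+1}}\cdots P_N^{\alpha_N}$. We have
$\nu_a(\alpha)-\nu_{a+1}(\alpha)=2^{-a}(-1)^{\alpha_a}\tau(L_\theta^*SL_\theta)$,
so
\[
\|\nu_a-\nu_{a+1}\|_{\ell^1}=\sum_\theta|\tau(L_\theta^*SL_\theta)|.
\]
Let a prime denote conjugation by $V_a$. For $L=L_\theta$, the equality
$\tau(L^*SL)=\tau(L'^*S'L')$ gives
\[
2\tau(L^*SL)=\tau\big(L^*(S+S')L\big)+\tau\big((L'-L)^*S'L'\big)
+\tau\big(L^*S'(L'-L)\big).
\]
We sum absolute values over $\theta$, and use the Cauchy--Schwarz inequality and
$\sum_\theta L_\theta L_\theta^*=1$. This yields
\[
2\|\nu_a-\nu_{a+1}\|_{\ell^1}\le\|S+S'\|_{\HS}
+2\Big(\sum_\theta\|L_\theta'-L_\theta\|_{\HS}^2\Big)^{1/2}.
\]
By Parseval's identity, the last sum is the average of $\|W'-W\|_{\HS}^2$ over
the products $W=S_{a+1}^{\beta_{a+1}}\cdots S_N^{\beta_N}$. Its square root is
thus at most $\sum_{b>a}\|S_b'-S_b\|_{\HS}$. Summing over $a$, we obtain
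$\|\mu-\nu_{N+1}\|_{\ell^1}\le\eta\le1/4$.

\emph{Step 3.} Let $H=\{\alpha:\mu(\alpha)>2^{1-N}\}$. Then
\[
\mu(H)\le2\sum_{\alpha\in H}\big(\mu(\alpha)-2^{-N}\big)
\le\|\mu-\nu_{N+1}\|_{\ell^1}\le\frac14 .
\]
Now \eqref{eq:atoms} gives $31/32\le1/4+\sqrt{2^{1-N}d}$. Hence
$2^{1-N}d\ge(23/32)^2>1/2$.
\end{proof}

\section{Proofs}

Throughout this section, $r=r(k,m)$, so that $m^r=2^k$. We begin with the matrix
inequality. Conjugation by powers of $T$ produces $kn$ pairs to which Lemma
\ref{lem:count} applies. The errors grow geometrically, which is why the roots
in Lemma \ref{lem:round} cost only a constant factor.

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Put
\[
C=6k^2\sum_{j\ge1}j\,m^{-j/8},\qquad \kappa=(4C)^{-8}<1.
\]
We claim that for every $n\ge1$,
\begin{equation}\label{eq:claim}
m^n\eps\le\kappa\quad\Longrightarrow\quad 4d\ge m^{rn}.
\end{equation}
Granting this, let $n$ be the least positive integer with $m^{rn}>4d$. Then
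$m^{n-1}\le(4d)^{1/r}$, so $\eps>\kappa m^{-n}\ge\kappa m^{-1}(4d)^{-1/r}$, as
required.

Assume $m^n\eps\le\kappa$. Let $A_{i,l}=T^lA_iT^{-l}$ and
$X_{i,l}=T^lX_iT^{-l}$. The numbers $e_h=\|A_{j,h}-A_j^{m^h}\|_{\tr}$ satisfy
$e_0=0$ and $e_{h+1}\le\eps+me_h$. Hence $e_h\le m^h\eps$. Each of $A_i$ and
$X_i$ conjugates $A_j$ to within $\eps$ of $\pm A_j$. If $h\ge1$, then $m^h$ is
even, so each of them commutes with $A_j^{m^h}$ up to $m^h\eps$. Consequently,
for $h\ge1$,
\begin{equation}\label{eq:prop}
\|A_iA_{j,h}-A_{j,h}A_i\|_{\tr}\le3m^h\eps,\qquad
\|X_iA_{j,h}-A_{j,h}X_i\|_{\tr}\le3m^h\eps .
\end{equation}

Order the $N=kn$ pairs $a=(i,l)$, with $1\le i\le k$ and $0\le l<n$, first by
$l$ and then by $i$. Put $U_a=A_{i,l}$ and $V_a=X_{i,l}$. Let
$a=(i,l)\le b=(j,l+h)$. Conjugate by $T^{-l}$, and use \eqref{eq:prop} if
$h\ge1$ and the hypothesis if $h=0$. This shows that
\[
U_aU_b-U_bU_a\qquad\text{and}\qquad V_aU_b-(-1)^{\delta_{ab}}U_bV_a
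\]
have $\|\cdot\|_{\tr}$-norm at most $3m^h\eps$. By \eqref{eq:norms}, their
HS-norm is at most $\gamma_h=(6m^h\eps)^{1/2}$.

Let $S_a=\sgn(\zeta_aU_a)$, with the $\zeta_a$ independent and uniform on the
circle. Lemma \ref{lem:round} and $m^h\eps\le1$ give
\[
\E\,\|V_aS_b-(-1)^{\delta_{ab}}S_bV_a\|_{\HS}\le(2\gamma_h)^{1/2}
\le3(m^h\eps)^{1/8}.
\]
For $a<b$ we apply the lemma first in $\zeta_a$ and then in $\zeta_b$. With
Jensen's inequality this gives
\begin{align*}
\E\,\|S_aS_b-S_bS_a\|_{\HS}
&\le\big(2\,\E\,\|U_aS_b-S_bU_a\|_{\HS}\big)^{1/2}\\
&\le\big(2(2\gamma_h)^{1/2}\big)^{1/2}\le3(m^h\eps)^{1/8}.
\end{align*}
There are at most $k^2(n-h)$ pairs $a\le b$ with a given $h$. So the quantity
$\eta$ of Lemma \ref{lem:count} satisfies
\[
\E\,\eta\le6k^2\sum_{h=0}^{n-1}(n-h)(m^h\eps)^{1/8}\le C(m^n\eps)^{1/8}
\le\frac14 .
\]
For some choice of the $\zeta_a$ the lemma applies, and $4d\ge2^{kn}=m^{rn}$.
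This proves \eqref{eq:claim}.
\end{proof}

\begin{remark}\label{rem:SV}
The group studied in \cite[Section 3]{SV} has a central involution $c$ and
elements $x,y,a$ with $xyx^{-1}=y^2$ and $[a,y]=c$. Since
$\|\cdot\|_{\tr}\le\|\cdot\|_{\HS}$, the case $k=1$, $m=2$ of Theorem
\ref{thm:ineq} applies to every $\eps$-representation in the HS-norm that sends
$c$ to $-1$. Its dimension is thus at least a constant times $\eps^{-1}$, which
matches the upper bound of \cite{SV}.
\end{remark}

\begin{proposition}\label{prop:obstruction}
Let $1\le p\le r$. Suppose that $t,a_i,x_i$ $(1\le i\le k)$ are elements of a
group $\Gamma$ with $[a_i,a_j]=1$ and $ta_it^{-1}=a_i^m$. Then no $p$-asymptotic
homomorphism $\psi_n:\Gamma\to\U(d_n)$ satisfies
\[
\|\psi_n([x_i,a_j])-(-1)^{\delta_{ij}}1\|_p\to0\qquad\text{for all }i,j.
\]
\end{proposition}

\begin{proof}
Otherwise, by \eqref{eq:norms}, the matrices $\psi_n(t),\psi_n(a_i),\psi_n(x_i)$
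satisfy the hypothesis of Theorem \ref{thm:ineq} with $\eps_n=o(d_n^{-1/p})$.
But the theorem gives $\eps_n\ge cd_n^{-1/r}\ge cd_n^{-1/p}$.
\end{proof}

For the positive half of Theorem \ref{thm:main}, we treat $J$ and the remaining
elements separately. The element $J$ is detected in a solvable quotient, which
we now define.

Let $\Omega$ be the compact space of arrays $\omega=(\omega_{i,l})$ with entries
in $\{0,1\}$, where $1\le i\le k$ and $l\in\Z$. Let $\sigma$ be the shift,
$(\sigma\omega)_{i,l}=\omega_{i,l+1}$, and let $\phi_i$ flip the entry $(i,0)$.
Put
\[
f_i(\omega)=\exp\Big(\pi\sqrt{-1}\,\sum_{l\ge0}m^{-l}\omega_{i,l}\Big).
\]
Since $m$ is even, $f_i\circ\sigma=f_i^m$. Also
$f_j\circ\phi_i=(-1)^{\delta_{ij}}f_j$. Hence the operators
\begin{equation}\label{eq:model}
t\xi=\xi\circ\sigma,\qquad a_i\xi=f_i\xi,\qquad x_i\xi=\xi\circ\phi_i,\qquad
J\xi=-\xi
\end{equation}
on $C(\Omega)$ define a representation of $\Gamma_{k,m}$. Let $\Sigma_{k,m}$ be
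its image. Each element of $\Sigma_{k,m}$ is uniquely of the form
$\xi\mapsto F\cdot(\xi\circ h)$, with $F$ continuous and unimodular and $h$ in
the metabelian group $\langle\sigma,\phi_1,\dots,\phi_k\rangle\cong(\Z/2)^k\wr\Z$.
The elements with $h=\mathrm{id}$ commute with each other, so $\Sigma_{k,m}$ is
solvable of derived length at most $3$.

\begin{proposition}\label{prop:sigma}
The group $\Sigma_{k,m}$ is $\scG_p$-approximated for every $p\in[1,\infty]$
with $p>r$.
\end{proposition}

\begin{proof}
Let $\Omega_n\subset\Omega$ be the set of fixed points of $\sigma^n$. It has
$2^{kn}=m^{rn}$ elements. Define unitaries on $\ell^2(\Omega_n)$ by the first
three formulas in \eqref{eq:model}, with $\phi_i$ replaced by the map that flips
all entries $(i,l)$ with $l\in n\Z$. This gives a representation $\Phi_n$ of the
free group on $t,a_i,x_i$. That free group maps onto $\Sigma_{k,m}$, since
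$J=[x_1,a_1]$.

Let $w$ be a word of length $L$, and let $n>2L$. Write its action on $C(\Omega)$
as $\xi\mapsto F\cdot(\xi\circ h)$, and write $\Phi_n(w)$ as
$\xi\mapsto F_n\cdot(\xi\circ h_n)$. Identifying $\{0,1\}$ with $\F_2$, we have
\[
h(\omega)=\sigma^e\omega+v,\qquad
h_n(\omega)=\sigma^e\omega+\sum_{j\in\Z}\sigma^{jn}v,
\]
where $|e|\le L$ and $v\in\Omega$ is supported in $|l|\le L$. Thus
$h_n=\mathrm{id}$ if and only if $h=\mathrm{id}$.

Now fix $\omega\in\Omega_n$, and apply to it the maps belonging to the letters
of $w$, one at a time, in both models. After $j$ letters the two resulting
arrays agree for $|l|<n-j$. The numbers $F(\omega)$ and $F_n(\omega)$ are
products of at most $L$ factors $f_i^{\pm1}$, evaluated at these arrays. If two
arrays agree for $|l|<n-L$, the values of $f_i$ at them differ by at most
$2\pi m^{L-n}$. Therefore
\begin{equation}\label{eq:F}
\max_{\omega\in\Omega_n}|F(\omega)-F_n(\omega)|\le2\pi Lm^{L-n}.
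\end{equation}

If $w$ is trivial in $\Sigma_{k,m}$, then $h=\mathrm{id}$ and $F=1$. So
$\|\Phi_n(w)-1\|_{\op}=O(m^{-n})$, and by \eqref{eq:norms}
\[
\|\Phi_n(w)-1\|_p=O\big(m^{n(r/p-1)}\big)\to0.
\]
Thus the $\Phi_n$ induce a $p$-asymptotic homomorphism of $\Sigma_{k,m}$.

Suppose that $w$ is nontrivial in $\Sigma_{k,m}$. If $h\ne\mathrm{id}$, then
$\Phi_n(w)$ sends some basis vector to an orthogonal one, so
$\|\Phi_n(w)-1\|_{\op}\ge\sqrt2$. If $h=\mathrm{id}$, then $F(\omega)\ne1$ for
some $\omega$. There are $\omega^{(n)}\in\Omega_n$ converging to $\omega$, and
\eqref{eq:F} gives $\liminf_n\|\Phi_n(w)-1\|_{\op}\ge|F(\omega)-1|>0$.
\end{proof}

The remaining elements are detected by rank one perturbations of genuine
representations.

\begin{proposition}\label{prop:modJ}
The group $\overline\Gamma=\Gamma_{k,m}/\langle J\rangle$ is
$\scG_p$-approximated for every $1\le p\le\infty$.
\end{proposition}

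\begin{proof}
Let
\[
B=\langle t,a_1,\dots,a_k\mid[a_i,a_j]=1,\ ta_it^{-1}=a_i^m\rangle
=\Z[\tfrac1m]^k\rtimes\Z,
\]
and let $C=\langle a_1,\dots,a_k\rangle=\Z^k$. Then $\overline\Gamma$ is the
quotient of the free product of $B$ with the free group on $x_1,\dots,x_k$ by
the relations $[x_i,c]=1$, $c\in C$. Killing the $x_i$ gives a retraction onto
the residually finite group $B$. By Lemma \ref{lem:visible}, it suffices to show
that each $g\ne1$ in the kernel of this retraction is $p$-visible.

Let $Y=\{1,\dots,k\}\times B/C$. For $y=(i,bC)\in Y$ fix a representative $b_y$
of $bC$, and put $x_y=b_yx_ib_y^{-1}$. These elements generate the kernel, so
\begin{equation}\label{eq:word}
g=x_{y_1}^{n_1}\cdots x_{y_l}^{n_l},\qquad l\ge1,\quad n_j\ne0,\quad
y_j\ne y_{j+1}.
\end{equation}

Put $M=m^n-1$. Let $\pi_n$ be the regular representation of the finite quotient
$(\Z/M)^k\rtimes\Z/n$ of $B$. Let $v_n$ be the normalized indicator function of
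the image of the box $\{1,\dots,n\}^k\subset C$. We claim that
\begin{equation}\label{eq:coef}
\langle\pi_n(b)v_n,v_n\rangle\to
\begin{cases}1&b\in C,\\0&b\notin C.\end{cases}
\end{equation}
For $b\in C$ this holds because the boxes are almost invariant. If $b$ has
nonzero image in $\Z$, the two vectors have disjoint supports for large $n$.
Finally let $b\in\Z[\frac1m]^k\setminus\Z^k$, with $m^jb\in\Z^k$. If the
supports meet, then $M$ divides $m^j(b-u)$ for some $u\in\Z^k$ with entries of
size at most $n$. This is a nonzero integer vector of size $O(n)$, so that is
impossible for large $n$.

Fix $s\in(0,1)$, to be chosen later, and a unimodular $\lambda$ that is not a
root of unity. Consider the representation $\rho_n=1\oplus\pi_n^{\oplus k}$ of
$B$. Let $\xi_i$ be the unit vector with component $\sqrt s$ in the trivial
summand, component $\sqrt{1-s}\,v_n$ in the $i$-th copy of $\pi_n$, and all
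other components zero. Write $P_\xi$ for the projection onto $\C\xi$. Extend
$\rho_n$ to the free product by
\[
\rho_n(x_i)=1+(\lambda-1)P_{\xi_i}.
\]
For $c\in C$, \eqref{eq:coef} gives
\[
\|\rho_n([x_i,c])-1\|_p\le2\|P_{\rho_n(c)\xi_i}-P_{\xi_i}\|_1
\le4\|\rho_n(c)\xi_i-\xi_i\|\to0.
\]
So the $\rho_n$ induce a $p$-asymptotic homomorphism of $\overline\Gamma$.

For $y=(i,bC)$ put $\xi_y=\rho_n(b_y)\xi_i$. These are unit vectors, and
$\langle\xi_y,\xi_{y'}\rangle\to s$ for $y\ne y'$ by \eqref{eq:coef}. The word
\eqref{eq:word} is sent to
\[
G_n=\prod_{j=1}^l\big(1+(\lambda^{n_j}-1)P_{\xi_{y_j}}\big).
\]
Choose $z\in Y\setminus\{y_1,\dots,y_l\}$ and expand the product. We find that
$\langle G_n\xi_z,\xi_z\rangle\to Q(s)$ for a polynomial $Q$ that does not
depend on $s$. A term with $h$ projections contributes a monomial of degree at
most $h+1$. Since $y_j\ne y_{j+1}$, the term with all $l$ projections
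contributes $s^{l+1}\prod_j(\lambda^{n_j}-1)$. Thus $Q$ is not constant, and we
may choose $s$ with $Q(s)\ne1$. Then
$\liminf_n\|G_n-1\|_p\ge|Q(s)-1|>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:model}, $J$ has order $2$ in $\Gamma_{k,m}$ and in $\Sigma_{k,m}$.
In a finite quotient, $a_1$ is conjugate to $a_1^m$, so its order is odd. It is
also conjugate to $Ja_1$, which forces $J=1$ in that quotient. Hence both groups
are of Deligne-type.

Let $p\le r$. If $J$ were $p$-visible in $\Gamma_{k,m}$, then Lemma
\ref{lem:character} with $Z=\langle J\rangle$ would contradict Proposition
\ref{prop:obstruction}. So every homomorphism from $\Gamma_{k,m}$ to a
$\scG_p$-approximated group kills $J$. In particular, neither $\Gamma_{k,m}$ nor
$\Sigma_{k,m}$ is $\scG_p$-approximated.

Let $p>r$. By Proposition \ref{prop:sigma}, $\Sigma_{k,m}$ is
$\scG_p$-approximated, and so $J$ is $p$-visible in $\Gamma_{k,m}$. All other
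nontrivial elements are $p$-visible by Proposition \ref{prop:modJ}. Lemma
\ref{lem:visible} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distinct}]
We have $r(k,2^j)=k/j$, which gives the first assertion. The last one follows
because every interval $[p,q)$ with $p<q$ contains a rational number. Given a
real $r>1$, take the direct sum of the groups $\Sigma_{k,2^j}$ over all pairs
with $k/j<r$. It is solvable of derived length at most $3$. By Lemma
\ref{lem:visible}, it is $\scG_p$-approximated exactly when all the summands
are, that is, when $p\ge r$.
\end{proof}

For Theorem \ref{thm:solvable} we need the following theorem of Strebel, with a
published proof by Santos Rego \cite[Theorem 1.2]{SR}.
\begin{quote}
Let $R$ be a finitely generated commutative ring that is not finitely generated
as a $\Z$-module. If the group $B(R)$ of upper triangular matrices in
$\mathrm{SL}_2(R)$ is finitely presented, then so is $\Ab_n(R)$ for every
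$n\ge4$.
\end{quote}
When $R$ is a domain and $R^\times$ is finitely generated, the action of $B(R)$
on $R$ by M\"obius transformations maps it with finite kernel onto a finite
index subgroup of $R\rtimes R^\times$. In that case it suffices to check that
$R\rtimes R^\times$ is finitely presented.

\begin{proof}[Proof of Theorem \ref{thm:solvable}(1)]
The group $\Z[\frac12]\rtimes\Z[\frac12]^\times$ contains
$\langle a,t\mid tat^{-1}=a^2\rangle$ with index $2$. So $\Ab_n(\Z[\frac12])$ is
finitely presented, and hence so is $\Delta_n$. Put $k=n-2$. The assignment
\begin{equation}\label{eq:abels}
\begin{gathered}
t\mapsto\diag(1,2,\dots,2,1),\qquad J\mapsto e_{1n}(\tfrac12),\\
a_i\mapsto e_{i+1,n}(1),\qquad x_i\mapsto e_{1,i+1}(\tfrac12)
\end{gathered}
\end{equation}
defines a homomorphism $\Gamma_{k,2}\to\Delta_n$ that does not kill $J$. By
Theorem \ref{thm:main}, $\Delta_n$ is not $\scG_p$-approximated for $p\le k$.

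Let $p>k$. We approximate a central character by characters of finite quotients;
compare \cite{CDE}, where Abels' group is shown to be MF. Put $M=2^N-1$. Let
$\pi_N$ be the representation of $\Ab_n(\Z[\frac12])$ on $\ell^2((\Z/M)^k)$
given by
\[
\pi_N\begin{pmatrix}1&u&y\\0&G&v\\0&0&1\end{pmatrix}\delta_w
=\exp\Big(2\pi\sqrt{-1}\,\frac{uw+y}{M}\Big)\,\delta_{Gw+v},
\]
where $G$ is a $k\times k$ block and all entries are first reduced modulo $M$.
Then $\|\pi_N(e_{1n}(1))-1\|_p\le2\pi M^{k/p-1}\to0$. So the $\pi_N$ induce a
$p$-asymptotic homomorphism of $\Delta_n$.

If $y=b/2^j$ with $b\in\Z$, then $y\equiv b2^{N-j}$ modulo $M$ for $N\ge j$.
Hence $\pi_N(e_{1n}(y))$ is a scalar tending to $\exp(2\pi\sqrt{-1}\,y)$. Every
nontrivial element of $e_{1n}(\Z[\frac12])/e_{1n}(\Z)$ is therefore $p$-visible.
Every element of $\Delta_n$ outside this subgroup survives in the finite group
$\Ab_n(\Z/M)/e_{1n}(\Z/M)$ for large $N$. We conclude by Lemma
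\ref{lem:visible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}(2)]
Let $R_0=\Z[s,s^{-1},(1+s)^{-1}]$, where $s$ is an indeterminate, and let
$R=R_0[\frac12]$. Baumslag's group $R_0\rtimes\langle s,1+s\rangle$ is finitely
presented \cite{Bau}. Its ascending HNN extension along the endomorphism that
doubles $R_0$ and fixes $\langle s,1+s\rangle$ is
$R\rtimes\langle2,s,1+s\rangle$. This group has index $2$ in
$R\rtimes R^\times$. Hence $\Ab_4(R)$ is finitely presented, and so is
\[
\widetilde\Lambda=\Ab_4(R)\rtimes\{\diag(u,1,1,1):u\in\langle s,1+s\rangle\}.
\]
The elements $s^i(1+s)^j$, $i,j\in\Z$, span $R_0$ additively. So $e_{14}(R_0)$
is the normal closure of $e_{14}(1)$ in $\widetilde\Lambda$, and
\[
\Lambda=\widetilde\Lambda/e_{14}(R_0)
\]
is finitely presented. The commutator subgroup of $\widetilde\Lambda$ lies in
the $4\times4$ unitriangular group, which is metabelian. Thus $\Lambda$ is
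solvable of derived length at most $3$, and it is MF because it is amenable
\cite{TWW}.

Fix $p<\infty$ and an integer $k\ge p$. We show that the subgroup
$H=\Ab_4(R)/e_{14}(R_0)$ of $\Lambda$ is not $\scG_p$-approximated. For
$h\in\F_2[s]$, let $z(h)\in H$ be the class of $e_{14}(\tilde h/2)$, where
$\tilde h\in\Z[s]$ is any lift of $h$. Since $\Z[s]\cap2R_0=2\Z[s]$, the map $z$
embeds the additive group of $\F_2[s]$ in the center of $H$. Let $f$ be the
product of all nonzero polynomials in $\F_2[s]$ of degree less than $k$. Put
$D=\deg f$ and
\[
Z=\{z(h):\deg h<D+k\}.
\]

Suppose that $z(f)$ is $p$-visible in $H$. Let $\chi$ and $\psi_n$ be given by
Lemma \ref{lem:character}. Write $\chi(z(h))=(-1)^{\ell(h)}$, so that $\ell$ is
$\F_2$-linear and $\ell(f)=1$. We claim that the linear map
\[
\{u\in\F_2[s]:\deg u\le D\}\to\F_2^k,\qquad
u\mapsto\big(\ell(u),\ell(us),\dots,\ell(us^{k-1})\big),
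\]
is onto. If it were not, there would be a nonzero $v$ of degree less than $k$
with $\ell(uv)=0$ for all such $u$. Taking $u=f/v$ contradicts $\ell(f)=1$.

We may thus choose $u_1,\dots,u_k$ of degree at most $D$ with
$\ell(u_is^{j-1})=\delta_{ij}$. In $H$, put
\[
t=\diag(1,2,1,1),\qquad a_j=e_{24}(s^{j-1}),\qquad x_i=e_{12}(\tilde u_i/2).
\]
The $a_j$ commute, $ta_jt^{-1}=a_j^2$, and $[x_i,a_j]=z(u_is^{j-1})\in Z$. So
$\psi_n$ sends $[x_i,a_j]$ asymptotically to $(-1)^{\delta_{ij}}$. As
$p\le k=r(k,2)$, this contradicts Proposition \ref{prop:obstruction}.

Hence $\Lambda$ is not $\scG_p$-approximated. In particular it is not residually
finite, and its derived length is exactly $3$ by \cite{Hall}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thom}]
Let $g_1,g_2,\dots$ list the nontrivial elements of a nilpotent group. The
subgroup $\langle g_1,\dots,g_n\rangle$ is residually finite. Take the regular
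representation of a finite quotient of it in which $g_1,\dots,g_n$ survive, and
extend it arbitrarily to a map on the whole group. These maps form a separating
$p$-asymptotic homomorphism.

Now choose $n\ge4$ with $n-2\ge p$. The group $\Delta_n$ is not
$\scG_p$-approximated, although it is a central quotient of the residually
finite group $\Ab_n(\Z[\frac12])$. Let $N\le\Delta_n$ be the image of the
unitriangular subgroup. It is nilpotent, hence $\scG_p$-approximated. The
subgroup $N\rtimes\langle\diag(1,2,\dots,2,1)\rangle$ contains the image of
\eqref{eq:abels}. By Theorem \ref{thm:main}, it is not $\scG_p$-approximated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Let $K=\ker_{\RF}(\Gamma)$, and let $\varphi_n$ be a separating $p$-asymptotic
homomorphism. We start as in \cite{BDL}. By \eqref{eq:norms}, $\varphi_n$ is
also a $q$-asymptotic homomorphism, so it is close in $\|\cdot\|_q$ to genuine
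representations. These kill $K$, because finitely generated linear groups are
residually finite. Thus
\begin{equation}\label{eq:K}
\|\varphi_n(g)-1\|_q\to0\qquad(g\in K).
\end{equation}

(1) Let $g\in K$ satisfy $g^e=1$ with $e\ge1$, and put $U_n=\varphi_n(g)$. Then
\[
\|(U_n-1)(1+U_n+\dots+U_n^{e-1})\|_p=\|U_n^e-1\|_p\to0.
\]
By \eqref{eq:K}, the second factor is within $o(1)$ of the scalar $e$ in the
operator norm. So $\|U_n-1\|_p\to0$, and $g=1$.

(2) For unitaries $U,V$ we have $UV-VU=(U-1)(V-1)-(V-1)(U-1)$. H\"older's
inequality therefore gives
\[
\|[U,V]-1\|_w\le2\|U-1\|_u\|V-1\|_v\qquad(1/w=1/u+1/v,\ w\ge1).
\]
Let $c=\lceil q/p\rceil$ and $g_1,\dots,g_c\in K$. Since $cp\ge q$,
\eqref{eq:K} holds in $\|\cdot\|_{cp}$. By induction on $j\le c$, the iterated
commutator of $\varphi_n(g_1),\dots,\varphi_n(g_j)$ is within $o(1)$ of $1$ in
$\|\cdot\|_{cp/j}$. Taking $j=c$ and using separation, we see that the iterated
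commutator of $g_1,\dots,g_c$ is trivial. So $K$ is nilpotent of class at most
$c-1<q/p$.

(3) It suffices to show that every $\scG_1$-approximated group is MF, since
\eqref{eq:K} with $p=q=\infty$ then gives $K=1$. We use the representation
$U\mapsto\wedge U$ of $\U(d)$ on the full exterior algebra of $\C^d$ (fermionic
second quantization). Let $U$ have eigenvalues $\exp(\sqrt{-1}\,\theta_j)$ with
$|\theta_j|\le\pi$. The eigenvalues of $\wedge U$ are the products of these over
all subsets of indices. Hence $\|{\wedge U}-1\|_{\op}\le\|U-1\|_1$.

Conversely, suppose that $\|U-1\|_1\ge\delta$ with $0<\delta\le1$, so that
$\sum_j|\theta_j|\ge\delta$. Then some subset sum of the $\theta_j$ has absolute
value in $[\delta/2,\pi]$. Indeed, either a single $\theta_j$ does, or all
$|\theta_j|$ are less than $\delta/2$, and we add up those of a suitable sign
until the absolute value first reaches $\delta/2$. Hence
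$\|{\wedge U}-1\|_{\op}\ge\delta/\pi$. The two estimates show that $\wedge$
turns a separating $1$-asymptotic homomorphism into a separating
$\infty$-asymptotic homomorphism.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abels} H. Abels, \emph{An example of a finitely presented solvable
group}, Homological group theory (Durham, 1977), London Math. Soc. Lecture Note
Ser. 36, 1979, 205--211.

\bibitem{BDL} B. Bachner, A. Dogon and A. Lubotzky, \emph{On
$L^1$-approximation of groups}, arXiv:2508.17392.

\bibitem{Bau} G. Baumslag, \emph{A finitely presented metabelian group with a
free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35}
(1972), 61--62.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H{\aa}stad, M. Kiwi and M. Sudan,
\emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory
\textbf{42} (1996), 1781--1795.

\bibitem{CDE} J. R. Carri\'on, M. Dadarlat and C. Eckhardt, \emph{On groups with
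quasidiagonal $C^*$-algebras}, J. Funct. Anal. \textbf{265} (2013), 135--152.

\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of
Math. \textbf{104} (1976), 73--115.

\bibitem{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky and A. Thom,
\emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math.
Sigma \textbf{8} (2020), e18.

\bibitem{FFSS} F. Fournier-Facio, R. Sauer and E. Schesler, \emph{Higher
Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{Hall} P. Hall, \emph{On the finiteness of certain soluble groups},
Proc. London Math. Soc. (3) \textbf{9} (1959), 595--622.

\bibitem{LO} A. Lubotzky and I. Oppenheim, \emph{Non $p$-norm approximated
groups}, J. Anal. Math. \textbf{141} (2020), 305--321.

\bibitem{SR} Y. Santos Rego, \emph{On the finiteness length of some soluble
linear groups}, Canad. J. Math. \textbf{74} (2022); numbering as in
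arXiv:1901.06704.

\bibitem{Slo} W. Slofstra, \emph{A group with at least subexponential
hyperlinear profile}, arXiv:1806.05267.

\bibitem{SV} W. Slofstra and T. Vidick, \emph{Entanglement in non-local games
and the hyperlinear profile of groups}, Ann. Henri Poincar\'e \textbf{19}
(2018), 2979--3005; arXiv:1711.10676.

\bibitem{Thom} A. Thom, \emph{Finitary approximations of groups and their
applications}, Proceedings of the ICM 2018; numbering as in arXiv:1712.01052.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of
nuclear $C^*$-algebras}, Ann. of Math. \textbf{185} (2017), 229--284.

\end{thebibliography}

\end{document}
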